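\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[a4paper]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Cb}{\mathbb{C}}
\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\Db}{\mathbb{D}}
\newcommand{\Rc}{\mathscr{R}}
\newcommand{\Sc}{\mathscr{S}}
\newcommand{\Lc}{\mathscr{L}}
\newcommand{\Tc}{\mathscr{T}}
\newcommand{\Nc}{\mathscr{N}}
\newcommand{\End}{{\rm End}}
\newcommand{\Gr}{{\rm Gr}}
\newcommand{\dist}{{\rm dist}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}

\title{Adding machines as chain recurrence classes\\ of endomorphisms of $\Pb^k$}
\author{Claude}
\date{Autonomous unpublished manuscript}

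\begin{document}
\maketitle

\begin{abstract}
We show that for $k\geq3$ and every large degree, a generic map in some open set of holomorphic endomorphisms of $\Pb^k$ has a continuum of chain recurrence classes which are adding machines. Thus the wild behavior found by Bonatti and D\'iaz among $C^1$-diffeomorphisms is locally generic in a finite dimensional algebraic family. The proof relies on a holomorphic correspondence of $\Cb^2$ which reappears, with time reversed, under renormalization.
\end{abstract}

\section{Introduction}
By Conley's theory \cite{conley}, the recurrent dynamics of a continuous map splits into elementary pieces, its \emph{chain recurrence classes}. A rational map of $\Pb^1$ has finitely many of them, and a complex H\'enon map has only one apart from its attracting or repelling cycles \cite{bs}. It is natural to ask whether holomorphic maps always have such a simple decomposition, with countably many pieces, each containing a periodic orbit. We prove that they do not.

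Let $\End_d(\Pb^k)$ be the space of holomorphic endomorphisms of $\Pb^k$ of algebraic degree $d\geq2$, and let $f$ be one of them. An \emph{$\eta$-pseudo-orbit} is a sequence $\xi_0,\dots,\xi_n$, $n\geq1$, with $\dist(f(\xi_i),\xi_{i+1})<\eta$. The \emph{chain recurrent set} $\Rc(f)$ consists of the points which lie on a closed $\eta$-pseudo-orbit for every $\eta>0$. Two such points are in the same \emph{class} if they lie on a common one for every $\eta$. A class is \emph{minimal} if no other class can be reached from it by arbitrarily fine pseudo-orbits. Finally, an \emph{adding machine} is the translation by $1$ on a Cantor group $\varprojlim\Zb/n_i\Zb$, where $n_i$ divides $n_{i+1}$ and $n_i\to\infty$.

\begin{theorem}\label{th-main}
Let $k\geq3$. For every large enough $d$, there are a non-empty open set $\mathscr U\subset\End_d(\Pb^k)$ and a dense $G_\delta$ subset of $\mathscr U$ in which every map $f$ has a continuum of chain recurrence classes $K$ such that $f_{|K}$ is topologically conjugate to an adding machine.
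\end{theorem}

This should be compared with the following result of Taflin, which came after work of Forn{\ae}ss-Weickert \cite{fw} in dimension $2$.

\begin{theorem}[\cite{t-attractor,t-chain}]\label{th-taflin}
An endomorphism of $\Pb^k$ has at most countably many minimal classes. Each of them has finitely many connected components, and those of zero entropy are attracting cycles.
\end{theorem}

By Theorem \ref{th-main}, none of these properties extends to all classes, even for generic maps. This answers the request made in \cite{t-chain} for new phenomena in the chain recurrent set. Maps with infinitely many attracting cycles were found by Gavosto \cite{gavosto} and Buzzard \cite{buzzard}. To our knowledge, no endomorphism of $\Pb^k$ was known to have uncountably many classes, or even one class without periodic points. Our method leaves open the case $k=2$ and the case of small degrees.

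For $C^1$-diffeomorphisms, the analogue of Theorem \ref{th-main} is due to Bonatti-D\'iaz \cite{bd}. We borrow their scheme of nested attracting and repelling regions, and the idea of a self-replicating property, developed in \cite{bcdg}. There are two obstacles in our setting.

First, by Montel's theorem, a small ball which is mapped strictly into itself carries only an attracting cycle. We get around this with \emph{correspondences}. Our return maps have very strongly expanded and contracted directions, and in the two remaining ones they are close to a multivalued map of $\Cb^2$. Such a map can send a ball strictly into itself and still have rich dynamics. We then have to prove that orbits which deviate in a strong direction are not chain recurrent.

Secondly, there are no local perturbations, so the same finite set of parameters has to serve at infinitely many scales. We obtain the required transversality from the following theorem of Gorbovickis-Taflin. Its second point is originally due to Fakhruddin.

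\begin{theorem}[{\cite[Theorems 1.2 and 1.6]{gt}}]\label{th-gt}
Let $k\geq3$, $d\geq2$ and $D(k,d):=(k+1)\big(\binom{d+k}{k}-k-1\big)$.
\begin{itemize}
\item[\textbf{1)}] Any $D(k,d)$ eigenvalue functions on $\End_d(\Pb^k)$, attached to distinct cycles of periods at least $4$, are algebraically independent.
\item[\textbf{2)}] For each $n$, the variety of pairs $(f,\xi)$, where $\xi$ is a periodic point of exact period $n$ with no eigenvalue equal to $1$, is irreducible.
\end{itemize}
\end{theorem}

Several other ideas come from earlier work. The covering argument in Section \ref{sec-leaves} is that of blenders \cite{bd-blender}, used for holomorphic maps in \cite{biebler,du-blender} and for tangent directions in \cite{br}. Secondary bifurcations are obtained by balancing two multipliers of a saddle, as in \cite{gts}; see \cite{ab,gtv,du-tangency} for related complex results. Rescaling along a cycle of tangencies to realize a prescribed composition of maps follows Turaev \cite{turaev}; see also \cite{bb} for polynomial families.

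\bigskip
\noindent\textbf{\textit{Organization of the paper.}} Section \ref{sec-crs} collects general facts. In Section \ref{sec-model} we build a model correspondence, define its copies, and state that copies reproduce (Theorem \ref{th-repro}). Section \ref{sec-leaves} finds many independent degenerate homoclinic orbits in any copy, and Section \ref{sec-renorm} assembles them into a new copy. Theorem \ref{th-main} is deduced in Section \ref{sec-proof}.

\section{The chain recurrent set and trapped subsets}\label{sec-crs}
We use the following classical facts \cite{conley,akin}. The compact set $\Rc(f)$ depends upper semicontinuously on $f$, and $\Rc(f^n)=\Rc(f)$. A class $K$ satisfies $f(K)=K$, and any two of its points are joined by arbitrarily fine pseudo-orbits contained in $K$. It is a finite union of classes of $f^n$, which $f$ permutes cyclically.

We need to treat both directions of time in the same way. For $\tau\in\Zb\setminus\{0\}$, let $\Gr_\tau(f)$ be the $k$-dimensional manifold of pairs $(\xi,\bar\xi)$ such that $\bar\xi=f^\tau(\xi)$ if $\tau>0$, or $\xi=f^{|\tau|}(\bar\xi)$ if $\tau<0$. A bar on a variable never denotes complex conjugation. Once $\tau$ is fixed, such a pair is a \emph{step}, with \emph{source} $\xi$ and \emph{target} $\bar\xi$, and an \emph{orbit} is a sequence of consecutive steps. We speak of $\Rc$-steps and $\Rc$-orbits when all their points are in $\Rc(f)$. The two ends of an $\Rc$-step are in the same class of $f^{|\tau|}$, and every $\Rc$-orbit can be continued indefinitely in both directions.

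\begin{lemma}\label{le-trap}
Let $B\subset\Pb^k$ be compact. Assume that every $\Rc$-step with source in $B$ has its target in the interior $B^\circ$. Then $\Rc(f)\cap B$ is a union of classes of $f^{|\tau|}$ and is contained in $B^\circ$.
\end{lemma}
\begin{proof}
Let $\tau>0$. A fine enough pseudo-orbit of $f^\tau$ in $\Rc(f)$ which starts in $B$ stays in $B$. Hence $\Rc(f)\cap B$ is a union of classes. It is then equal to its image, which lies in $B^\circ$.

If $\tau<0$, the first case applies to $|\tau|$ and $\Pb^k\setminus B^\circ$. So $\Rc(f)\cap B^\circ$ is a union of classes. By assumption, the class of any point of $\Rc(f)\cap B$ meets $B^\circ$.
\end{proof}

\section{A model correspondence and its copies}\label{sec-model}
We use the maximum norm on $\Cb^n$ and write $\Db^n_r$ for the open polydisc of radius $r$. Points of $\Cb^2$ are denoted by $z=(x,y)$ or $w=(w_1,w_2)$. Let $\Sc$ be the semigroup generated by the affine automorphisms of $\Cb^2$ and by $F(x,y)=(x^2,y)$. Let $\overline\Sc$ be its closure for locally uniform convergence.

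\begin{lemma}\label{le-approx}
The semigroup $\overline\Sc$ contains the maps $(x,e^{p(x)}y+q(x))$, where $p,q$ are polynomials. Moreover, let $E_1,\dots,E_r\subset\Cb^2$ be compact sets whose first projections lie in disjoint closed discs, and let $g_1,\dots,g_r\in\overline\Sc$. Then there are elements of $\Sc$ arbitrarily close to $g_j$ on $E_j$ for all $j$.
\end{lemma}
\begin{proof}
Consider the polynomial vector fields whose local flows, in all complex time directions, are limits of elements of $\Sc$. By the product formulas of Anders\'en-Lempert theory \cite[Chapter 4]{forstneric}, they form a Lie algebra. It contains the affine fields. It also contains $x^2\partial_x$ and $y^2\partial_y$, by Euler's scheme, since $(x+cx^2,y)\in\Sc$. Thus it contains $[x\partial_y,y^2\partial_y]=2xy\partial_y$ and, by taking brackets with $x^2\partial_x$, all the fields $x^n\partial_y$ and $x^ny\partial_y$. This gives the first claim.

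Call a family of compact sets \emph{separated} if one of the two coordinates sends them into disjoint closed discs. By the first claim and Runge's theorem, any tuple of maps $(x,a_jy+b_jx+c_j)$, $a_j\neq0$, can be approximated near $(E_j)$. If the $c_j$ are far apart, the images are separated by both coordinates, and we can repeat with $x$ and $y$ exchanged. This gives arbitrary linear parts. Adjusting the translations one coordinate at a time, we obtain every tuple of affine automorphisms which sends a separated family to a separated family.

Next, separate the sets by vertical translations, move all but one of them by $(x,y)\mapsto(1+\eta x,y)$, apply $F$, and move them back by $(x,y)\mapsto((x-1)/2\eta,y)$. As $\eta\to0$, this applies $F$ to one set and translations to the others. By induction, we obtain every tuple in $\Sc$ with separated images.

Finally, let $g_j=(g_j^1,g_j^2)\in\Sc$ be arbitrary, and choose distinct $2^r$-th roots of unity $\zeta_j$. For small $\eta$, the maps $(\zeta_j(1+\eta g_j^1),g_j^2)$ have separated images. Compose them with $((x^{2^r}-1)/2^r\eta,y)\in\Sc$ and let $\eta\to0$.
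\end{proof}

We now fix $k\geq3$ and a finite set of symbols. There are \emph{regular} symbols $0,1,\dots$, with points $\beta_j$ which are $1/20$-dense in the closed unit disc, $\beta_0=0$ and $\beta_1=1$. There are $3k+9$ \emph{singular} symbols, $k+3$ for each of three types: \emph{tangency}, \emph{fold} and \emph{cofold}. There is one more symbol $*$.

Let $\pi$ be a small multiple of the $(k+3)$-th iterate of $x^2+1$. Its critical points are simple, and it has $k+3$ critical values, all in $\Db_1\setminus\{0\}$. Put
$$Q(w):=(\pi(w_1),w_2),\qquad Q\in\Sc.$$
Choose distinct points $\alpha_j\in\Db_1$, one for each symbol, such that $\alpha_0=0$ and $\alpha_j$ is a critical value exactly when $j$ is a cofold. For a large $\lambda_0>10^{200}$, let
$$K_j(r):=\{|\lambda_0(x-\alpha_j)|<r,\ |y|<r\}.$$
If $\lambda_0$ is large enough, the components of all the sets $Q^{-1}(K_j(100))$ project into disjoint closed discs. For $j\neq*$, choose one component $W_j$, which contains critical points if $j$ is a cofold.

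We use coordinates $(\zeta,y)$ on $W_j$, with $y=w_2$. If $j$ is not a cofold, $\zeta:=\lambda_0(\pi(w_1)-\alpha_j)$. If $j$ is a cofold, $\zeta$ is an affine function of $w_1$ such that
$$\lambda_0(\pi(w_1)-\alpha_j)=\chi_j(\zeta)=\zeta^2+O(\lambda_0^{-1/2}\zeta^3).$$
Let $v\in\Cb^{3k+9}$ be indexed by the singular symbols and write $y':=y-v_j$. Define $P^j$ on $W_j$ by
\begin{equation}\label{eq-ideal}
\begin{array}{llll}
\text{regular:}&(\zeta,\ y/10+\beta_j),\qquad&\text{tangency:}&(\zeta^2+y',\ \zeta),\\[2pt]
\text{fold:}&(\zeta,\ (\zeta-y')^2),&\text{cofold:}&(\zeta+y',\ y').
\end{array}
\end{equation}
We fix $\epsilon>0$, small in terms of the data chosen so far. The conditions on $\epsilon$ in Sections \ref{sec-leaves} and \ref{sec-renorm} involve only these data.

\begin{lemma}\label{le-model}
There are $R>300$ and a family $P_v\in\Sc$, $|v|<2$, with the following properties for $|v|\leq1$.
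\begin{itemize}
\item[\textbf{1)}] $P_v$ is a fixed word in the generators, in which $v$ enters only through diagonal linear factors, holomorphically.
\item[\textbf{2)}] $P_v$ is $\epsilon$-close to $P^j$ on each $W_j$. It is $\epsilon$-close to $(\alpha_*,0)$ on all the other components of the sets $Q^{-1}(K_j(100))$, including those for $j=*$.
\item[\textbf{3)}] If $|P_v(w)|\leq R+1$ then $|Q(w)|\leq R/2$.
\end{itemize}
\end{lemma}
\begin{proof}
For $v=0$, the maps \eqref{eq-ideal} and the constant maps are in $\overline\Sc$. Lemma \ref{le-approx} approximates them on the components, enlarged to $|w_2|\leq102$. Precompose with the shears $(w_1,w_2-v_jp_j(w_1))$, where the polynomial $p_j$ is close to $1$ on $W_j$ and to $0$ on the other components. Such a shear equals $DSD^{-1}S^{-2}$, with $S(w)=(w_1,w_2-p_j(w_1))$ and $D(w)=(w_1,(2+v_j)w_2)$. Approximating $S$ and $S^{-2}$ in $\Sc$ gives \textbf{1)} and \textbf{2)}.

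The resulting maps satisfy $|P_v(w)|\geq c|w|-C$ with $c>0$. Postcompose them with the $N$-th iterate of $(x+\eta x^2,y+\eta y^2)$, where $2^N>\deg\pi$ and $\eta$ is so small that \textbf{2)} persists. Then $|P_v(w)|/|Q(w)|\to\infty$ as $w\to\infty$, which gives \textbf{3)}.
\end{proof}

Our \emph{model} is the correspondence $Q(w)\mapsto P_v(w)$. By \textbf{3)}, its inverse sends $\Db^2_R$ strictly into itself. Fix an open polydisc $W\supset\{|Q|\leq R+1\}$ and a number $R'$ larger than $|Q|+1$ and $|P_v|+1$ on $\overline W$, for $|v|\leq1$.

\begin{definition}\label{def-copy}
A \emph{copy} of the model consists of integers $\tau\neq0$ and $k_u,k_s\geq0$ with $k_u+k_s=k-2$, and of a holomorphic family $(f_a,\varphi_a,\Psi_a)$, indexed by $a=(v,v')\in\Lambda:=\Db_1^{3k+9}\times\Delta$, where $\Delta$ is a ball, such that:
\begin{itemize}
\item[\textbf{(C1)}] $a\mapsto f_a\in\End_d(\Pb^k)$ is a submersion, and $\varphi_a$ embeds $\Db_3^{k_u}\times\Db^2_{R'}\times\Db_3^{k_s}$ in $\Pb^k$;
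\item[\textbf{(C2)}] $\Psi_a\colon\Db_2^{k_u}\times W\times\Db_2^{k_s}\to\Gr_\tau(f_a)$ has the form
$$\Psi_a(\bar t,w,s)=\big(\varphi_a(T,Z,s),\ \varphi_a(\bar t,\bar Z,S)\big),$$
where $|T|$, $|S|$, $|Z-Q(w)|$ and $|\bar Z-P_v(w)|$ are less than $\epsilon$;
\item[\textbf{(C3)}] every $\Rc$-step with source in $B_a:=\varphi_a(\{|t|\leq1,|z|\leq R,|s|\leq1\})$ is of the form $\Psi_a(\bar t,w,s)$ with $|\bar t|<1$.
\end{itemize}
The copy is \emph{closed} if every $\Rc$-step with target in $B_a$ has its source in $B_a^\circ$. In this case, for $|v|<1/2$, the sets $f_a^j(\Rc(f_a)\cap B_a)$, $0\leq j<|\tau|$, are called \emph{pieces}, and their union is a \emph{cell} of $f_a$ of period $|\tau|$.
\end{definition}

Thus a step strongly expands $t$ and strongly contracts $s$. By Lemma \ref{le-trap} applied to $-\tau$, each piece is a union of classes of $f_a^{|\tau|}$. Hence a cell is a union of classes of $f_a$. It is the set of points of $\Rc(f_a)$ having one of their first $|\tau|$ iterates in $B_a$, or equivalently in $B_a^\circ$. In particular it is open and closed in $\Rc(f_a)$.

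\begin{lemma}\label{le-thick}
Let $(f_v,\varphi_v,\Psi_v)$ be holomorphic near $\{|v|\leq1\}$, with $\varphi_v$ an embedding as above. Assume that, for $|v|\leq1$, \textbf{(C2)} holds near the closure of its domain and \textbf{(C3)} holds. Then this family is the slice $v'=0$ of a copy. If it satisfies the closedness condition, so does the copy for $\Delta$ small.
\end{lemma}
\begin{proof}
Add an arbitrary small homogeneous polynomial map $v'$ of degree $d$ to a lift of $f_v$, and keep $\varphi_v$. This gives \textbf{(C1)}. One of the two projections identifies $\Gr_\tau$ with $\Pb^k$, so $\Psi_v$ can be transported to the perturbed map. A reparametrization close to the identity restores the form \textbf{(C2)}.

The fibers of $w\mapsto Z$ over $\{|z|<R+1/2\}$ are compact analytic subsets of $W$, hence finite. So $\Psi_v$ is locally finite, and thus open, at the points used in \textbf{(C3)}. A neighborhood of the compact set of steps in \textbf{(C3)} therefore stays in the image of $\{|\bar t|<1\}$ after perturbation. Upper semicontinuity of $\Rc$ gives \textbf{(C3)}, as well as closedness.
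\end{proof}

\begin{proposition}\label{prop-exist}
For every large $d$, there is a copy in $\End_d(\Pb^k)$.
\end{proposition}
\begin{proof}
Take $\tau=1$, $k_u=1$, $k_s=k-3$, and let $\varphi$ be the standard affine chart. Put $M:=2R'$. Choose $\eta$ small, then $d$ large, and write $w=(t/\eta,y)$. Define $f_v(t,z,s)=(\bar t,\bar z,\bar s)$ by
$$\bar t=\frac{\pi(w_1)-x}{\eta}+\Big(\frac t2\Big)^d,\qquad \bar z=P_v(w)+\Big(\Big(\frac xM\Big)^d,\Big(\frac yM\Big)^d\Big),\qquad \bar s_i=\Big(\frac{s_i}M\Big)^d.$$
This map extends to $\Pb^k$. Solving the first equation for $x$ gives $\Psi_v$ and \textbf{(C2)}.

Let $\|\xi\|:=\max(|t|/2,|z|/M,|s|/M)$. For large $d$, $\|\xi\|\geq3/2$ implies $\|f_v(\xi)\|\geq2\|\xi\|$. So $\|\xi\|\leq3/2$ on $\Rc(f_v)\cap\Cb^k$. If a point of this set has $|z|\leq R'$, then $|P_v(w)|\leq2M$, and hence $|t|\leq C\eta$ with $C$ independent of $\eta$ and $d$.

Now consider an $\Rc$-step with source in $B$. The bound $|\bar t|\leq3$ gives $|Q(w)-z|\leq4\eta$. Thus $w\in W$ and $|\bar z|\leq R'$. By the previous remark, $|\bar t|\leq C\eta<1$. This is \textbf{(C3)}, and Lemma \ref{le-thick} concludes.
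\end{proof}

In any copy, the steps with $w\in W_0$ have a saddle fixed point $p_a$ near $\varphi_a(0)$. In particular, cells are not empty. The next two sections prove the following statement.

\begin{theorem}\label{th-repro}
Let $d$ be large enough in terms of $k$. Consider a copy in $\End_d(\Pb^k)$, a non-empty open set $\Lambda'\subset\Lambda\cap\{|v|<1/2\}$ and $\eta>0$. Then there is a closed copy, whose period is a multiple of $|\tau|$, with the following property. Each of its maps equals $f_a$ for some $a\in\Lambda'$, and the corresponding cell does not contain $p_a$, has one piece in the $\eta$-neighborhood of $p_a$, and has all its pieces of diameter less than $\eta$.
\end{theorem}

\section{Dynamics in the spaces of leaves}\label{sec-leaves}
We fix a copy and use the coordinates $(t,z,s)$ given by $\varphi_a$. The \emph{branch} $j$ is the restriction of $\Psi_a$ to $w\in W_j$. It is $O(\epsilon)$-close to the ideal branch
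$$t=0,\qquad z=Q(w),\qquad \bar z=P^j(w),\qquad \bar s=0.$$
As $(Q,P^j)$ is an immersion, the branch gives local coordinates on $\Gr_\tau$. The equations solved in this section are small perturbations of their ideal versions, and we use the implicit function theorem and Cauchy's estimates on slightly smaller domains without further mention. Constants in bounds $O(\epsilon)$ and $O(\sqrt\epsilon)$ depend only on the data fixed before $\epsilon$. All objects depend holomorphically on $a$.

\begin{lemma}\label{le-det}
Let $j\neq*$. An $\Rc$-step whose source satisfies $|t|,|s|\leq1$ and $z\in K_j(90)$ belongs to the branch $j$ and has $|\bar t|<1$.
\end{lemma}
\begin{proof}
By \textbf{(C3)} and Lemma \ref{le-model}, the box $\{|t|,|s|\leq1,\ z\in\overline{K_*(1)}\}$ satisfies the assumption of Lemma \ref{le-trap}. The given step has $Q(w)\in K_j(100)$. If $w\notin W_j$, its target is in this box. Then so is its source, which is false.
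\end{proof}

We next keep track of the strong directions. A \emph{past jet} at $(t_0,z_0,s_0)$ is the $2$-jet at $(t_0,z_0)$ of a pair of maps $\gamma(t,z)\in\Cb^{k_s}$, $\kappa(t,z)\in\Cb^2$, with $\gamma(t_0,z_0)=s_0$ and $\kappa(t_0,z)\equiv z$. It represents the manifold $\{s=\gamma(t,z)\}$ fibered by the level sets of $\kappa$. We identify it with the vector of Taylor coefficients of $(\gamma-s_0,\kappa-z)$. \emph{Future jets} are defined by exchanging $t$ and $s$.

A step of a regular branch transports such a fibered manifold from its source to its target. For the ideal branch, the result is always $\{\bar s=0\}$ fibered by $\bar z$, i.e.\ the zero jet. Hence past jets of norm at most $1$ are sent to past jets of norm $O(\epsilon)$. The same holds backward for future jets.

An \emph{unstable leaf} is a holomorphic graph $(t,x)\mapsto(y,s)$ over $\{|t|<3/2,|x|<60\}$, with a holomorphic field of past jets along it. We describe it by
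$$y_0:=y(0,0),\qquad \mathbf e:=\epsilon^{-1/2}(y-y_0,\ s,\ \text{jet}).$$
Let $\Lc^-$ be the set of leaves with $|y_0|<3$ and $\|\mathbf e\|_\infty<1$, a convex domain in a Banach space. In the same way, \emph{stable leaves} are graphs $(y,s)\mapsto(x,t)$ with future jets. They form a domain $\Lc^+$ with coordinates $(x_0,\mathbf e)$.

A regular branch $j$ acts by graph transform, forward on $\Lc^-$ and backward on $\Lc^+$. The transformed graphs satisfy
$$\bar y=\beta_j+\tfrac1{10}\,y(0,\alpha_j+\bar x/\lambda_0)+O(\epsilon),\qquad x=\alpha_j+\lambda_0^{-1}\,\bar x(\beta_j+y/10,0)+O(\epsilon)$$
respectively, and their other components are $O(\epsilon)$. So we get holomorphic maps
\begin{equation}\label{eq-graph}
\begin{aligned}
\Tc_j^-(y_0,\mathbf e)&=(\beta_j,0)+\tfrac1{10}(y_0,N_j^-\mathbf e)+O(\sqrt\epsilon),\\
\Tc_j^+(x_0,\mathbf e)&=(\alpha_j,0)+\lambda_0^{-1}(x_0,N_j^+\mathbf e)+O(\sqrt\epsilon),
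\end{aligned}
\end{equation}
where the $N_j^\pm$ are linear and, by the Schwarz lemma, have norm at most $1/7$. These estimates hold on slightly larger domains, hence in the $C^1$ sense. Call a vector \emph{horizontal} if its first coordinate is non-zero and is at least as large as its $\mathbf e$-component. By \eqref{eq-graph}, the $\Tc_j^\pm$ are contractions. They preserve horizontality, both of tangent vectors and of differences of two leaves.

For a word $\omega=\omega_1\cdots\omega_n$ in the regular symbols, put $\Tc^\pm_\omega:=\Tc^\pm_{\omega_1}\circ\cdots\circ\Tc^\pm_{\omega_n}$. Let $L_0^\pm$ be the fixed point of $\Tc_0^\pm$, and let $L^\pm(\omega):=\Tc^\pm_\omega(L_0^\pm)$. For infinite words we take the limit. A point of $L^+(\omega)$ has a forward orbit which follows the branches $\omega000\cdots$ and tends to $p=p_a$, and similarly backward for $L^-(\omega)$. Each periodic sequence of regular symbols gives a saddle periodic orbit, obtained by intersecting the corresponding leaves. Its \emph{multipliers} are the eigenvalues of the corresponding iterate of $f^{|\tau|}$, inverted if $\tau<0$.

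\begin{lemma}\label{le-koenigs}
Let $\omega$ be a non-empty finite word, $\Tc:=\Tc^\pm_\omega$, and let $L_*$ be the fixed point of $\Tc$. There are $\sigma\neq0$, a horizontal vector $E$ and a holomorphic function $\vartheta$ such that
$$\Tc^n(L)=L_*+\sigma^n\vartheta(L)E+o(\sigma^n),$$
locally uniformly in $a$ and $L$. If $L-L_*$ is horizontal then $\vartheta(L)\neq0$, and $d\vartheta$ vanishes on no horizontal vector. Moreover $\sigma$ (for $\Tc^-$) or $1/\sigma$ (for $\Tc^+$) is a multiplier of the associated periodic orbit.
\end{lemma}
\begin{proof}
By \eqref{eq-graph} and the cone criterion, $D\Tc(L_*)$ has a simple, strictly dominant eigenvalue $\sigma$ with a horizontal eigenvector $E$. The dual linear form $l$ is comparable to the norm on horizontal vectors. The non-linear terms are quadratic, so $\Tc^n(L)-L_*=O(\sigma^n)$ and the expansion follows. Along the orbit of a horizontal difference $L-L_*$, or of a horizontal tangent vector, the $n$-th iteration multiplies $l$ by a non-zero number $\sigma(1+O(\sigma^n))$. This gives both non-vanishing claims.

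Finally, intersect each leaf with the leaf of the opposite kind through the periodic point. This semiconjugates $\Tc$ to the forward (for $\Tc^-$) or backward (for $\Tc^+$) return map on that leaf. The differential of the semiconjugacy does not vanish on the horizontal vector $E$.
\end{proof}

The point $p$ has multipliers $\lambda=\lambda_0+O(\epsilon)$ and $\mu=1/10+O(\epsilon)$. It has $k_u$ others whose inverses are $O(\epsilon)$, and $k_s$ others which are $O(\epsilon)$. The corresponding invariant subspaces are close to the coordinate ones. For $\omega=0$, Lemma \ref{le-koenigs} thus gives $\sigma=\mu$ on $\Lc^-$ and $\sigma=1/\lambda$ on $\Lc^+$.

We turn to the singular branches. Suppose a step of the branch $j$ has a past jet at its source and a future jet at its target, both of norm $O(\sqrt\epsilon)$. The nearby steps which go from the first manifold to the second form a surface parametrized by $w$. The two fibrations define on it an \emph{entry map} and an \emph{exit map} to $\Cb^2$. Their $2$-jets at the given step are well defined and $O(\sqrt\epsilon)$-close to those of $Q$ and $P^j$.

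For $L^\pm\in\Lc^\pm$ we define a number $\Phi_j(L^-,L^+)$ as follows.
\begin{itemize}
\item Let $j$ be a tangency, and write $L^+$ as $(\bar x,\bar t)=(x^+,t^+)(\bar y,\bar s)$. The steps with source on $L^-$ and with $\bar t=t^+(\bar y,\bar s)$ form a curve parametrized by $\zeta$. Then $\Phi_j$ is the critical value of $\bar x-x^+(\bar y,\bar s)$ at its critical point near $\zeta=0$.
\item Let $j$ be a fold. There is a unique step from $L^-$ to $L^+$, and $\Phi_j$ is half the Jacobian of its exit map with respect to $(\zeta,y)$.
\item Let $j$ be a cofold. Again there is a unique step from $L^-$ to $L^+$. We put $\Phi_j:=-(\chi_j')^{-1}(\lambda_0\,{\rm Jac})$, where ${\rm Jac}$ is the Jacobian of its entry map.
\end{itemize}
In all three cases, \eqref{eq-ideal} gives
\begin{equation}\label{eq-phi}
\Phi_j(L^-,L^+)=y_0-x_0-v_j+O(\sqrt\epsilon).
\end{equation}
An \emph{itinerary} is a triple $\bw=(\omega^-,j,\omega^+)$, where $j$ is singular and $\omega^\pm$ are finite regular words. Its type is that of $j$. Put $\Phi_\bw(a):=\Phi_j(L^-(\omega^-),L^+(\omega^+))$. If $\Phi_\bw(a)=0$, the distinguished step from $L^-(\omega^-)$ to $L^+(\omega^+)$ extends to an orbit homoclinic to $p$. We call it a \emph{singular orbit}.

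\begin{proposition}\label{prop-many}
Prescribe a list of $J$ types, with $J+k+3\leq D(k,d)$. Every non-empty open set $\Lambda'\subset\Lambda\cap\{|v|<1/2\}$ contains a submanifold $\Sigma$ of dimension $J$ such that:
\begin{itemize}
\item[\textbf{1)}] the eigenvalues of $Df^{|\tau|}(p)$ are constant on $\Sigma$, distinct, non-zero, and satisfy Siegel's Diophantine condition;
\item[\textbf{2)}] for some itineraries $\bw_1,\dots,\bw_J$ of the prescribed types, $(\Phi_{\bw_1},\dots,\Phi_{\bw_J})$ is a biholomorphism from $\Sigma$ to a neighborhood of $0$ in $\Cb^J$.
\end{itemize}
\end{proposition}
\begin{proof}
\emph{Choice of a parameter.} The $k$ eigenvalues of a single cycle are algebraically independent. Indeed, this is clear for a point of a product map $(x_1^d+c_1,\dots,x_k^d+c_k)$ whose coordinates all have the same period, and it extends to any cycle by Theorem \ref{th-gt} \textbf{2)}.

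Choose $J+k+3$ words $\varpi$ which begin with a non-zero symbol and give distinct cycles of $f$ of periods at least $4$. Let $\sigma_\varpi$ be the number attached to $\Tc^+_\varpi$ by Lemma \ref{le-koenigs}. It is a non-zero power of an eigenvalue of the cycle. By Theorem \ref{th-gt} and \textbf{(C1)}, on a dense open subset of $\Lambda'$ the forms $d\sigma_\varpi$ are independent and the eigenvalues at $p$ define a submersion.

Pick $a_0$ in this subset such that these eigenvalues are distinct, non-zero and Diophantine, and $\mu$ generates a dense subgroup of $\Cb^*/\lambda^\Zb$. These conditions have full measure. Every point of $\Cb^*$ is then a limit of numbers $\lambda^n\mu^m$ with $m,n\to+\infty$. Let $\Lambda_0$ be the level set of the eigenvalues through $a_0$. It has codimension $k$.

\smallskip
\emph{One singular orbit of each type.} At $a_0$, by \eqref{eq-phi}, the zero set of $\Phi_j(\cdot,L_0^+)$ is a graph $y_0=\psi(\mathbf e)$, where $|\psi(0)|\leq1$ and $\psi$ is $1/100$-Lipschitz. Given such a graph, choose $i$ with $|\beta_i-\psi(0)|\leq1/20$. By \eqref{eq-graph}, its preimage under $\Tc_i^-$ is a graph of the same kind. Repeating this, we get an infinite word $\omega_j$ such that $\Phi_j(L^-(\omega_j),L_0^+)$ vanishes at $a_0$.

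On $\Lambda$, this function is a constant minus $v_j$, up to $O(\sqrt\epsilon)$. So these $3k+9$ functions have independent differentials at $a_0$. After restriction to $\Lambda_0$, those of a given type still span a space of dimension at least $3$. We can therefore select one symbol of each type so that the three restricted differentials are independent. Replace their words by long finite truncations, still denoted by $\omega_j$. The three functions then vanish on a submanifold $\Lambda_1\subset\Lambda_0$ of codimension $3$, containing a point $a_1$ close to $a_0$.

\smallskip
\emph{Secondary singular orbits.} Let $j$ be a selected symbol, and let $\omega$ be a finite word which begins with a non-zero symbol. Put $X_\omega:=\vartheta(L^+(\omega))$, where $\vartheta$ is attached to $\Tc_0^+$. For $\bw=(\omega_j0^m1,\,j,\,0^n\omega)$, Lemma \ref{le-koenigs} and Taylor's formula give
\begin{equation}\label{eq-second}
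\Phi_\bw=A_j\,\mu^m+B_j\,X_\omega\,\lambda^{-n}+o(|\mu|^m+|\lambda|^{-n}),
\end{equation}
locally uniformly on $\Lambda_1$. The holomorphic functions $A_j$, $B_j$ and $X_\omega$ do not vanish. Indeed, $L^-(1)-L_0^-$ and $L^+(\omega)-L_0^+$ are horizontal, as their $\mathbf e$-components are $O(\sqrt\epsilon)$. Moreover, by \eqref{eq-phi}, the partial differentials of $\Phi_j$ do not vanish on horizontal vectors.

Let $\mathscr V\subset T^*_{a_1}\Lambda_1$ be spanned by the forms $d\log(X_\omega/X_{\omega'})$. Lemma \ref{le-koenigs}, applied to $\Tc_\varpi^+$ and to $\Tc_0^+$, gives $X_{\varpi^n}=c+c'\sigma_\varpi^n+o(\sigma_\varpi^n)$, where $c'$ does not vanish. Hence, locally uniformly,
$$\sigma_\varpi=\lim_{n\to\infty}\frac{X_{\varpi^{n+2}}-X_{\varpi^{n+1}}}{X_{\varpi^{n+1}}-X_{\varpi^{n}}}.$$
These quotients depend only on ratios of the $X_\omega$. So each $d\sigma_\varpi$ belongs to $\mathscr V$, and $\dim\mathscr V\geq J$ because $\Lambda_1$ has codimension $k+3$.

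Let $j_i$ be the selected symbol of the $i$-th prescribed type. For fixed $i$, the forms $d\log(B_{j_i}X_\omega/A_{j_i})$ span a space containing $\mathscr V$. So we can choose words $\omega^{(1)},\dots,\omega^{(J)}$ successively such that the functions $\Theta_i:=-B_{j_i}X_{\omega^{(i)}}/A_{j_i}$ have independent differentials at $a_1$. They are coordinates on some $J$-dimensional submanifold of $\Lambda_1$ through $a_1$.

For each $i$, let $m,n\to\infty$ with $\lambda^n\mu^m\to\Theta_i(a_1)$. Since $\lambda$ and $\mu$ are constant on $\Lambda_1$, \eqref{eq-second} gives
$$\lambda^n\Phi_{\bw_i}\longrightarrow A_{j_i}\,(\Theta_i(a_1)-\Theta_i).$$
Far enough in these sequences, the $\Phi_{\bw_i}$ have a non-degenerate common zero near $a_1$ on that submanifold. We take for $\Sigma$ a neighborhood of this zero.
\end{proof}

It remains to control chain recurrence in the $t$-direction. Let $(\xi_n)_{n\in\Zb}$ be a singular orbit, with singular step $(\xi_0,\xi_1)$, or the constant orbit $p$. For $n\leq0$, consider the graphs $t\mapsto(z,s)$ over $\{|t|<3/2\}$ which pass through $\xi_n$ and have oscillation at most $1$. The transform of such a graph by a regular branch depends only on its values for $|t|<\epsilon$. So it has oscillation $O(\epsilon)$, and the graph transform contracts by a factor $O(\epsilon)$. This yields an invariant sequence of graphs, the \emph{strong discs} of the points $\xi_n$, $n\leq0$.

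\begin{lemma}\label{le-isol}
Let $n_0\leq0$. If an $\Rc$-orbit $(\xi'_n)_{n\geq n_0}$ starts on the strong disc of $\xi_{n_0}$, with $|t|\leq1$, then $\xi_n'=\xi_n$ for all $n\geq n_0$.
\end{lemma}
\begin{proof}
By Lemma \ref{le-det} and induction, $\xi'_n$ stays on the strong discs up to time $0$, and $(\xi'_0,\xi'_1)$ is in the same branch as $(\xi_0,\xi_1)$. For $n\geq1$, let $l_n=O(\epsilon)$ be the linear part of the graph $t=\gamma(z,s)$ in the future jet at $\xi_n$, and put
$$\rho_n:=t'_n-t_n-l_n(z'_n-z_n,s'_n-s_n),\qquad \Delta_n:=|z'_n-z_n|+|s'_n-s_n|.$$
We claim that $|t_n'|<1$ and $\Delta_n^2=O(\epsilon)|\rho_n|$ for all $n\geq1$, with a uniform constant.

Consider first the branch used at time $0$, and let $w^0,w'$ be the parameters of the two steps. Write the strong disc of $\xi_0$ as $(z,s)=(\psi^z,\psi^s)(t)$. The equation $s=\psi^s(T)$ and the definition of $\rho=\rho_1$ determine $(\bar t,s)$ as a function of $(\rho,w)$. The remaining condition for the source to be on the disc is
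$$\widehat Q(\rho,w):=Z-\psi^z(T)=0,\qquad\text{where }\ \widehat Q=Q(w)-z_0+O(\epsilon).$$
We have $\widehat Q(0,w^0)=0$ and $\widehat Q(0,w')=O(\epsilon)|\rho_1|$. If the branch is not a cofold, $Q$ is injective on it and $|w'-w^0|=O(\epsilon)|\rho_1|$.

For a cofold, the equation $\Phi_\bw=0$ provides a non-zero vector in the kernel of the entry map. Its source is tangent to the strong disc and its target satisfies $d\rho=0$. So $w^0$ is a critical point of $\widehat Q(0,\cdot)$. This map is a perturbation of $(\chi_j(\zeta)/\lambda_0,y)$, up to a constant. On the zero curve of its second component, its first component has two zeros by Rouch\'e's theorem, and both are at $w^0$. Hence $|\widehat Q(0,w)|\geq c|w-w^0|^2$ with a uniform $c>0$. In all cases $|w'-w^0|^2=O(\epsilon)|\rho_1|$, which gives the claim for $n=1$.

Assume the claim at time $n$. Then $\Delta_n=O(\sqrt\epsilon)$, so by Lemma \ref{le-det} the two orbits use the same regular branch and $|t'_{n+1}|<1$. On this branch, use $(\rho_{n+1},z_n'-z_n,s_n'-s_n)$ as coordinates. The function $\rho_n$ is $O(\epsilon)$ and vanishes at the origin. By invariance of the future jets, its differential there vanishes on $\{\rho_{n+1}=0\}$. Therefore
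$$|\rho_n|=O(\epsilon)(|\rho_{n+1}|+\Delta_n^2),\qquad \Delta_{n+1}=O(\Delta_n+\epsilon|\rho_{n+1}|).$$
Using only $\Delta_n^2\leq|\rho_n|$, we get $|\rho_n|=O(\epsilon)|\rho_{n+1}|$ and then the claim at time $n+1$.

The sequence $\rho_n$ is bounded and $|\rho_n|\leq|\rho_{n+1}|/2$. So $\rho_n=0$ and $\Delta_n=0$ for all $n\geq1$, and $w'=w^0$. Thus $\xi'_n=\xi_n$ for $n\geq0$. A step between strong discs is determined by its target, so the same holds for $n<0$.
\end{proof}

\section{Renormalization}\label{sec-renorm}
This section proves Theorem \ref{th-repro}. We build a return map close to the \emph{inverse} of the model. By Lemma \ref{le-model} \textbf{3)}, it will trap the chain recurrent points of a small box. Read backward, it will be a closed copy.

\step{Step 1. Decomposition of the inverse model.} A \emph{link} is a relation between $(X_i,Y_i)$ and $(X_{i+1},Y_{i+1})$, given by
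\begin{equation}\label{eq-turn}
\bar X_i=c_i+c_i'X_i+Y_i,\qquad \bar Y_i=X_i,
\end{equation}
followed by one of three \emph{junctions}, where $b_ib_i'\neq0$:
\begin{equation}\label{eq-junction}
\begin{array}{lll}
\text{linear:}&\bar X_i=b_iX_{i+1},\quad&Y_{i+1}=b_i'\bar Y_i,\\[2pt]
\text{fold:}&\bar X_i=X_{i+1},&Y_{i+1}=\bar Y_i^2,\\[2pt]
\text{cofold:}&\bar X_i=X_{i+1}^2,&Y_{i+1}=\bar Y_i.
\end{array}
\end{equation}
A \emph{block} is a sequence of four links. Unless otherwise stated, $c_i=c_i'=0$ and the junctions are linear with $b_i=b_i'=1$, so that a link exchanges the two coordinates. A block whose first junction is a fold gives $F$. A block whose last junction is a cofold gives $F^{-1}$. Blocks with linear junctions and general coefficients give all diagonal maps and all affine shears along either axis, and these generate the affine group.

We can thus write the correspondence $P_v(w)\mapsto Q(w)$ as a chain of blocks: first the inverses of the factors of $P_v$, then the factors of $Q$. We insert an identity block after each non-linear block. Let $I$ be the number of links. The value of $(X_i,Y_i)$ between the two halves of the chain is $w$. The equations express all the other variables, one after another, as polynomials in $w$.

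The first link of a block gets the pair $(\ell_i,m_i)=(4,6)$, and the others get the following pairs:
\begin{equation}\label{eq-table}
\begin{array}{lllll}
\text{affine block:}&(4,6),&(4,6),&(4,6),&(4,6),\\
\text{block }F:&(4,6),&(5,8),&(4,6),&(4,6),\\
\text{block }F^{-1}:&(4,6),&(5,7),&(6,9),&(6,11).
\end{array}
\end{equation}
Indices of constants are taken modulo $I$. Put $\nu_i:=1$ at a cofold junction and $\nu_i:=(m_i-\ell_{i+1})/2$ otherwise. Then $1/2\leq\nu_i\leq2$ and $\ell_i<m_i<2\ell_i$. One checks from \eqref{eq-table} that
\begin{equation}\label{eq-ineq}
\begin{array}{ll}
\text{linear junction:}&\ell_i<m_{i+1}<\min(2\ell_i,\ \ell_i+\ell_{i+1}+\nu_i),\\[2pt]
\text{fold junction:}&m_{i+1}=2\ell_i,\quad \ell_{i+1}+\nu_i>\ell_i,\\[2pt]
\text{cofold junction:}&m_i-\nu_i=2(\ell_{i+1}+\nu_i),\quad m_{i+1}=\ell_i>\ell_{i+1}+\nu_i.
\end{array}
\end{equation}
All the strict inequalities have a margin of at least $1/2$.

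Each link will use two singular orbits. The first is a tangency. The second is a cofold if the junction is a cofold, and a fold otherwise. The number $J:=2I$ depends only on $k$, and we assume that $D(k,d)\geq J+k+3$. We apply Proposition \ref{prop-many} and identify $\Sigma$ with a neighborhood of $a=0$ in $\Cb^J$. From now on $v$ denotes the parameter of the new copy, and all estimates are uniform for $v$ near the closed unit polydisc.

\step{Step 2. Linear coordinates and excursions.} By Siegel's theorem (see e.g.\ \cite{poschel}), there are coordinates near $p$, again denoted by $(t,x,y,s)$, in which the local step is
$$(t,x,y,s)\mapsto(Ut,\lambda x,\mu y,Vs).$$
As the eigenvalues are constant on $\Sigma$, the majorant estimates are uniform and these coordinates are holomorphic in $a$. The matrices $U,V$ are diagonal. By the choice of $\lambda_0$ and $\epsilon$,
$$\|U^{-1}\|,\|V\|\leq|\lambda|^{-1000},\qquad |\mu|=|\lambda|^{-\theta}\ \text{ with }\ 0<\theta<1/100.$$
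Near $p$, the leaf $L_0^-$ is $\{y=0,s=0\}$. Its past jets are those of $\{s=0\}$ fibered by $z$, and the strong discs are the fibers. Indeed, the Taylor coefficients of these jets and the slopes of these discs are bounded near $p$ and invariant, while the linear map contracts them. Likewise $L_0^+=\{t=0,x=0\}$, with the future jets of $\{t=0\}$ fibered by $z$.

Let $\Nc:=\{|t|\leq\delta,\ |x|,|y|,|s|\leq\delta'\}$, inside the $\eta/2$-neighborhood of $p$. If $\delta'$ is small with respect to $\delta$ and $a$ is close to $0$, then:
\begin{itemize}
\item[\textbf{(a)}] an $\Rc$-step with source in $\Nc$ is the linear step, and its target has $|\bar t|\leq\delta$;
\item[\textbf{(b)}] $|t|\leq C|x|^{1000}$ on $\Rc(f_a)\cap\Nc$.
\end{itemize}
To see \textbf{(a)}, let $\delta'\to0$ and $a\to0$. Any limit of $\Rc$-orbits starting in $\Nc$ is an $\Rc$-orbit of $f_0$ starting on the strong disc of $p$. It is constant by Lemma \ref{le-isol}. So both ends of the step tend to $p$. For \textbf{(b)}, note that by \textbf{(a)} the orbit stays in $\Nc$ as long as $|\lambda^jx|\leq\delta'$, and that $|t|\leq\delta|\lambda|^{-1000j}$ for these $j$.

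On each of our $J$ singular orbits, choose a segment containing the singular step, from a point $(t^*,x^*,0,0)$ to a point $(0,0,y^*,s^*)$, both in the interior of $\Nc$. We call it an \emph{excursion}. The same compactness argument gives:
\begin{itemize}
\item[\textbf{(c)}] if $\Rc$-orbits start in $\Nc$ with $(x,y,s)\to(x^*,0,0)$ and $a\to0$, then their initial segments converge to the excursion.
\end{itemize}

The orbit segments close to an excursion form a manifold of dimension $k$. Let $(t,x,y,s)$ and $(\bar t,\bar x,\bar y,\bar s)$ be their end points. By the description of the jets above, $\{s=0,\bar t=0\}$ is the surface on which the entry and exit maps of the singular step were defined. The linearized equations also have a two-dimensional space of solutions, so $(s,\bar t)$ is a submersion. On this surface, $(x,y)$ and $(\bar x,\bar y)$ are the entry and exit maps, followed by local biholomorphisms which send the leaves to $\{y=0\}$ and $\{\bar x=0\}$. Comparing $2$-jets with \eqref{eq-ideal}, we obtain the following normal forms. Derivatives written without argument are taken at the excursion, for $a=0$.
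\begin{itemize}
\item For a tangency, $(\bar t,x,y,s)$ are coordinates. On the surface, $\bar x=h(x,y)$ and $\bar y=g(x,y)$, with $h_x=0$ and $h_{xx}h_yg_x\neq0$.
\item For a fold or a cofold, $(\bar t,\bar x,y,s)$ are coordinates. On the surface, $x=H(\bar x,y)$ and $\bar y=G(\bar x,y)$. For a fold, $G_y=0$ and $G_{yy}H_{\bar x}\neq0$. For a cofold, $H_{\bar x}=0$ and $H_{\bar x\bar x}G_y\neq0$.
\end{itemize}
Moreover, up to a non-vanishing factor, the function $\Phi_\bw(a)$ equals
\begin{equation}\label{eq-unfold}
\text{the critical value of }h(\cdot,0),\qquad G_y(0,0),\qquad H_{\bar x}(0,0)
\end{equation}
for a tangency, a fold and a cofold respectively. In the last two cases this is the same Jacobian in other coordinates. In the first case, both critical values are comparable to the squared distance between the two homoclinic orbits into which the tangency splits.

\step{Step 3. Rescaling.} Let $n$ be a large even integer. For $i=1,\dots,I$, we follow the $i$-th tangency excursion, then $N=N_i:=\nu_in$ linear steps, then the second excursion of the link, then $N$ more linear steps. We call the whole sequence a \emph{tour}.

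We first set $\bar t=0$ and $s=0$ in every excursion. Let $(x_i,y_i)$ and $(\bar x_i,\bar y_i)$ be the planar coordinates of the two ends of the $i$-th tangency excursion. Omitting the index on $h,g,H,G$, the equations of a tour are
$$(\bar x_i,\bar y_i)=(h,g)(x_i,y_i),\qquad (\lambda^{N}\bar x_i,\ \mu^{-N}y_{i+1})=(H,G)(\lambda^{-N}x_{i+1},\ \mu^N\bar y_i).$$
We will choose centers $x_i^0,\bar y_i^0$, close to the values $x^*,y^*$ of the $i$-th tangency, and scales $r_i,e_i\in\Cb^*$. Put $o_i=(o_i^1,o_i^2):=(\lambda^{-N}x^0_{i+1},\mu^N\bar y_i^0)$ and
$$\bar x_i^0(\bar y):=\lambda^{-N}H(o_i^1,\mu^N\bar y),\qquad y_{i+1}^0(x):=\mu^NG(\lambda^{-N}x,o_i^2).$$
Define the rescaled variables by
\begin{equation}\label{eq-rescale}
\begin{aligned}
x_i&=x_i^0+r_iX_i,&\qquad y_i&=y_i^0(x_i)+e_iY_i/h_y,\\
\bar y_i&=\bar y_i^0+g_xr_i\bar Y_i,&\bar x_i&=\bar x_i^0(\bar y_i)+e_i\bar X_i.
\end{aligned}
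\end{equation}
At the $i$-th junction, set
$$\delta_x:=\lambda^{-N}r_{i+1},\qquad \delta_y:=\mu^Ng_xr_i,\qquad \Delta_x:=\lambda^Ne_i,\qquad \Delta_y:=\mu^{-N}e_{i+1}/h_y,$$
where $g_x$ belongs to the $i$-th tangency and $h_y$ to the next one. With $\hat x:=o_i^1+\delta_xX_{i+1}$ and $\hat y:=o_i^2+\delta_y\bar Y_i$, the junction equations are exactly
\begin{equation}\label{eq-exact}
\Delta_x\bar X_i=H(\hat x,\hat y)-H(o_i^1,\hat y),\qquad \Delta_yY_{i+1}=G(\hat x,\hat y)-G(\hat x,o_i^2).
\end{equation}

We impose the following relations on the scales:
\begin{equation}\label{eq-scales}
\begin{array}{lll}
\text{linear:}&H_{\bar x}\delta_x=b_i\Delta_x,\\[2pt]
\text{fold:}&H_{\bar x}\delta_x=\Delta_x,&G_{yy}\delta_y^2=2\Delta_y,\\[2pt]
\text{cofold:}&H_{\bar x\bar x}\delta_x^2=2\Delta_x,\quad&G_y\delta_y=\Delta_y.
\end{array}
\end{equation}
The first relation of each line gives $e_i$ in terms of $r_{i+1}$. At a non-linear junction, the second one then gives $r_{i+2}$ in terms of $r_i$. Thanks to the identity blocks, these pairs $\{i,i+2\}$ are disjoint. We take $r_i:=|\lambda|^{-\ell_in}$ for every index not determined in this way.

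Say that a quantity has \emph{order} $q$ if it is comparable to $|\lambda|^{-qn}$. By the equalities in \eqref{eq-ineq} and the definition of $\nu_i$, the orders of $r_i$ and $e_i$ are $\ell_i$ and $m_i$, up to $2\theta$. The orders of $\delta_x,\delta_y,\Delta_x,\Delta_y$ are $\ell_{i+1}+\nu_i$, $\ell_i$, $m_i-\nu_i$, $m_{i+1}$, up to $4\theta$. So all these numbers tend to $0$, as do $e_i/r_i$ and $r_i^2/e_i$. By the inequalities in \eqref{eq-ineq}, the following ratios also tend to $0$:
\begin{equation}\label{eq-small}
\frac{\Delta_y}{\delta_y},\ \frac{\delta_y^2}{\Delta_y},\ \frac{\delta_x\delta_y}{\Delta_y}\ \text{ (linear)},\qquad \frac{\delta_x}{\delta_y}\ \text{ (fold)},\qquad \frac{\delta_y}{\delta_x}\ \text{ (cofold)}.
\end{equation}

We now choose the centers and the parameter. In the coordinates $(x,y-y_i^0(x))$ and $(\bar x-\bar x_i^0(\bar y),\bar y)$, the $i$-th tangency becomes a map $(\tilde h,\tilde g)$, which tends to $(h,g)$ on a fixed domain as $n\to\infty$. We require
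$$\tilde g(x_i^0,0)=\bar y_i^0,\qquad \tilde h(x_i^0,0)=c_ie_i,\qquad \tilde h_x(x_i^0,0)=c_i'e_i/r_i,$$
and also, according to the junction,
$$G_y(o_i)=b_i'\Delta_y/\delta_y\ \text{ (linear)},\qquad G_y(o_i)=0\ \text{ (fold)},\qquad H_{\bar x}(o_i)=0\ \text{ (cofold)}.$$
These are $4I$ equations in the $4I$ unknowns $(x_i^0,\bar y_i^0,a)$. They converge to the system
$$g(x_i^0,0)=\bar y_i^0,\qquad h(x_i^0,0)=h_x(x_i^0,0)=0,\qquad G_y(0,0)=0\ \text{ or }\ H_{\bar x}(0,0)=0.$$
The excursions, with $a=0$, are a solution of the latter. It is non-degenerate, because $h_{xx}\neq0$ and the functions \eqref{eq-unfold} are coordinates on $\Sigma$. So for large $n$ our equations have a solution which is holomorphic in $v$ and tends to this one. In particular $a=a(v)\to0$.

With these choices, Taylor's formula gives
$$\bar X_i=c_i+c_i'X_i+Y_i+O(r_i^2/e_i)+o(1),\qquad \bar Y_i=X_i+O(e_i/r_i)+o(1).$$
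Thus the tangency equations converge to \eqref{eq-turn}. By \eqref{eq-scales} and \eqref{eq-small}, the equations \eqref{eq-exact}, divided by $\Delta_x$ and $\Delta_y$, converge to \eqref{eq-junction}. Both convergences are uniform on bounded sets.

\step{Step 4. The strong coordinates.} Near the beginning of the first excursion, complete $(X_1,Y_1)$ into a chart $(\mathsf t,X,Y,\mathsf s)$ by
$$t=t^*+\delta_0\mathsf t,\qquad s=|\lambda|^{-100n}\mathsf s,$$
where $\delta_0>0$ is fixed and $|t^*|+3\delta_0<\delta$. We use this chart at both ends of the tour.

Prescribe the initial value of $\mathsf s$ and the final value of $\mathsf t$, both of norm less than $3$. In each excursion, $\bar t$ is $U^{-N}$ times the next value of $t$. Except in the first excursion, $s$ is $V^N$ times the previous value of $\bar s$. Here $N\geq n/2$. By the contraction principle, these equations determine all the $\bar t$ and $s$ as holomorphic functions of the other variables, of size $O(|\lambda|^{-100n})$. All the scales of Step 3 have order less than $12$, so the rescaled equations change by $o(1)$. Moreover, the initial $\mathsf t$ and the final $\mathsf s$ tend to $0$.

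The limit system is solved explicitly in terms of $w$. By the implicit function theorem, we obtain a holomorphic family of tours, parametrized by the initial $\mathsf s$, by $w$ near $\overline W$, and by the final $\mathsf t$. Their initial and final points are
\begin{equation}\label{eq-tour}
\big(o(1),\ P_v(w)+o(1),\ \mathsf s\big)\quad\text{and}\quad\big(\mathsf t,\ Q(w)+o(1),\ o(1)\big).
\end{equation}
By local uniqueness, for large $n$ this family contains every tour with parameters in this range whose rescaled variables lie in a given bounded set.

Let $\tau'$ be $-\tau$ times the number of steps in a tour. Read each tour backward, and exchange the roles of $\mathsf t$ and $\mathsf s$, and of $k_u$ and $k_s$. Then \eqref{eq-tour} is condition \textbf{(C2)} for $f_{a(v)}$ and $\tau'$. The corresponding box is $B':=\{|\mathsf t|,|\mathsf s|\leq1,\ |(X,Y)|\leq R\}\subset\Nc$.

\step{Step 5. Chain recurrent points of the new box.} We claim that, for large $n$, every $\Rc$-orbit (for $\tau$) starting in $B'$ makes a tour whose rescaled variables are bounded independently of $n$. We argue link by link. Suppose the orbit is at a point of $\Nc$ with $(X_i,Y_i)$ bounded and $s=O(|\lambda|^{-100n})$.

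By \textbf{(c)}, it follows the $i$-th tangency excursion. By Step 3, the planar image $(h,g)(x_i,y_i)$ has bounded rescaled coordinates. In particular $h(x_i,y_i)=O(\lambda^{-N})$. By \textbf{(b)}, the true image differs from the planar one by $O(|\bar x_i|^{1000}+|\lambda|^{-100n})$. Since $\bar x_i\to0$, it follows that $\bar x_i=O(\lambda^{-N})$, and that this difference is $O(|\lambda|^{-100n})$. Hence $(\bar X_i,\bar Y_i)$ is bounded, and $\lambda^N\bar x_i$ tends to the value $x^*$ of the next excursion.

By \textbf{(a)} and \textbf{(c)}, the orbit makes $N$ linear steps and follows that excursion. Write its final $x$-coordinate as $o_i^1+\rho$, where $\rho\to0$. Using \textbf{(b)} again, we get
$$H(o_i^1+\rho,\hat y)-H(o_i^1,\hat y)=\Delta_x\bar X_i+O(|\rho|^{1000}+|\lambda|^{-100n}).$$
For a fold excursion, the left-hand side is comparable to $\rho$. For a cofold excursion, it is $(H_{\bar x\bar x}/2+o(1))\rho^2+O(\delta_y\rho)$. In both cases \eqref{eq-scales} and \eqref{eq-small} give $\rho=O(\delta_x)$, so $X_{i+1}=\rho/\delta_x$ is bounded. (A cofold has two images, and both are kept in the tour. This is why linear junctions are made with folds only.)

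By \textbf{(b)}, the strong variables are again negligible. By \textbf{(a)}, the orbit makes $N$ more linear steps, and the second junction equation shows that $Y_{i+1}$ is bounded. This proves the claim. One more application of \textbf{(c)} shows that the final $\mathsf t$ tends to $0$.

Such a tour nearly solves the limit system, so $|P_v(w)|\leq R+1$. By Lemma \ref{le-model}, $|Q(w)|\leq R/2$. The tour therefore belongs to the family \eqref{eq-tour} and ends in the interior of $B'$. This is the closedness condition for $\tau'$. By Lemma \ref{le-trap}, $\Rc(f)\cap B'$ is a union of classes of $f^{|\tau'|}$ contained in the interior of $B'$. So an $\Rc$-step for $\tau'$ with source in $B'$ has its target in this interior, and hence is one of the reversed tours \eqref{eq-tour}. This is \textbf{(C3)}.

It remains to check the properties of the cell. The box $B'$ is $\eta$-close to $p$. It contains no point of the $f$-orbit of $p$, since a constant orbit does not make a tour. All tours of $\Rc$-orbits are $o(1)$-close to each other along the excursions and at their ends. They are also $o(1)$-close along the linear parts, since there the difference of each coordinate is largest at one of the two ends. So the images of $\Rc(f)\cap B'$ under the iterates of $f^{|\tau|}$ have diameter $o(1)$. As $\tau$ is fixed, the same holds for all the pieces.

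We fix a large $n$ and apply Lemma \ref{le-thick}. For $\Delta$ small, these properties persist by upper semicontinuity, and by \textbf{(C1)} all the new maps come from parameters of $\Lambda'$ close to $a(v)$. This proves Theorem \ref{th-repro}.\qed

\section{Consequences for chain recurrence classes}\label{sec-proof}
\begin{proof}[Proof of Theorem \ref{th-main}]
Let $d$ be large, and let $\mathscr U$ be the set of maps in $\End_d(\Pb^k)$ which have a cell. It is open by \textbf{(C1)}. It is not empty, by Proposition \ref{prop-exist} and Theorem \ref{th-repro}.

Let $\Omega$ range over the finite unions of elements of a countable basis of $\Pb^k$. Denote by $O(\Omega,n)$ the set of $f$ such that $\Rc(f)\cap\partial\Omega=\varnothing$ and $\Rc(f)\cap\Omega$ is a cell of period $n$. Every cell has this form, since it is open and closed in $\Rc(f)$. If the cell of $f_a$ in some closed copy is $\Rc(f_a)\cap\Omega$, with $\Rc(f_a)\cap\partial\Omega=\varnothing$, then the same holds for nearby parameters. This follows from upper semicontinuity and the description of cells after Definition \ref{def-copy}. So $O(\Omega,n)$ is open.

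Say that a cell is \emph{$m$-fine} if its pieces have diameter less than $1/m$ and it has no periodic point of period at most $m$. Let $O(\Omega,n,m)$ be the set of $f\in O(\Omega,n)$ for which $\Rc(f)\cap\Omega$ contains two disjoint $m$-fine cells whose periods are multiples of $n$. It is open for the same reason.

We show that it is dense in $O(\Omega,n)$. Take a small open set $\Lambda'$ of parameters in a closed copy whose cell is $\Rc(f_a)\cap\Omega$. Choose $\eta<1/m$ such that, on $\Lambda'$, the $\eta$-neighborhood of the saddle $p_a$ lies in $\Omega$ and contains no other point of period at most $m$. Theorem \ref{th-repro} gives an $m$-fine cell in $\Rc(f_a)\cap\Omega$, for $a$ in a non-empty open subset of $\Lambda'$. After shrinking this subset, the cell stays at distance more than some $\eta'\in(0,\eta)$ from $p_a$. A second application of Theorem \ref{th-repro}, with $\eta'$, gives another $m$-fine cell, one piece of which misses the first cell. Every class in the second cell meets this piece, so the two cells are disjoint.

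By Baire's theorem, the maps in $\mathscr U$ which lie in
$$O(\Omega,n,m)\ \cup\ \big(\mathscr U\setminus\overline{O(\Omega,n)}\big)$$
for all $\Omega,n,m$ form a dense $G_\delta$ subset of $\mathscr U$. Let $f$ be such a map. For every $m$, each cell of $f$ contains two disjoint $m$-fine cells whose periods are multiples of its own. We thus obtain a binary tree of nested cells, in which the cells of depth $m$ are $m$-fine and pairwise disjoint. The intersection along an infinite branch is a non-empty union of classes, and distinct branches give disjoint intersections. Hence there is a continuum of such classes.

Let $K$ be one of them, and let $n_1\mid n_2\mid\cdots$ be the periods along its branch. The classes of $f^{n_m}$ in $K$ form a finite partition of $K$ into closed sets, which $f$ permutes cyclically. Each of them lies in a piece of the cell of depth $m$, so it has diameter less than $1/m$. These partitions refine one another. They therefore conjugate $f_{|K}$ to the translation by $1$ on an inverse limit of finite cyclic groups. Since $K$ has no periodic point, this limit is infinite, and $f_{|K}$ is an adding machine.
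\end{proof}

\end{document}
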